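\documentclass{article}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\HH{\mathbb H}
\def\E{\mathbb E}
\def\cC{\mathcal C}
\def\cF{\mathcal F}
\DeclareMathOperator{\ent}{ent}
\DeclareMathOperator{\inj}{inj}

\begin{document}

\title{Horocycle flows with a Bernoulli cross-section\\ on geometrically infinite hyperbolic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Every hyperbolic surface of finite area has an infinite cover on which the horocycle flow is ergodic for the Liouville measure, and its first return map to a smooth transversal is a Bernoulli shift of infinite entropy. This unipotent flow is therefore a time change of the Poisson process. In the other direction, on any hyperbolic surface, a conservative ergodic invariant Radon measure has zero entropy unless the injectivity radius tends to infinity along almost every geodesic ray. We show that no rate of growth can be added to this conclusion.
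\end{abstract}

\section{Introduction}

Gurevich \cite{Gu} proved that the horocycle flow of a compact hyperbolic surface has zero entropy, and Ratner \cite{Ra} that it is a measurable time change of a linear flow on the torus. Both results reflect the slow, polynomial, divergence of nearby horocycles.

On geometrically infinite surfaces, much of the classical theory has been recovered under the assumption that geodesic rays keep meeting loops of bounded length. Hypotheses of this kind lead to the classification of invariant Radon measures by Ledrappier and Sarig \cite{LS}, Sarig \cite{Sa}, and Landesberg and Lindenstrauss \cite{LL}. With a similar hypothesis, Schapira \cite{Scha} showed that both halves of a dense horocycle are dense, and she showed that this can fail without it.

Other failures are now known. Farre, Landesberg and Minsky \cite{FLM} found fractal orbit closures on $\Z$-covers. With Dal'bo \cite{DFLM}, they constructed nontrivial minimal sets, and conservative invariant Radon measures which are singular with respect to the geodesic flow.

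These examples concern exceptional orbits or singular measures. They leave open whether the flow keeps its parabolic character for the Liouville measure itself. The first test is entropy, and this is again a question about half-horocycles: the entropy vanishes exactly when the itinerary of one half of a typical horocycle, through any finite partition of a transversal, determines the itinerary of the other half.

We show that the entropy vanishes in the presence of bounded loops, and that in general the two halves can be independent.

Let us fix some notation. Surfaces are complete, connected and oriented. On the unit tangent bundle of $S=\Gamma\backslash\HH$ we consider the geodesic flow $(g^t)$ and the unstable horocycle flow $(h^s)$, and $\inj(v)$ is the injectivity radius of $S$ at the base point of $v$. A {\em box} is a compact rectangle $\Sigma$ in a weak stable leaf; it is transverse to the horocycle flow. A conservative ergodic $(h^s)$-invariant Radon measure $m$ induces a finite measure $\mu$ on $\Sigma$, which is preserved by the first return map $T_\Sigma$. Following Abramov \cite{Ab} and Krengel \cite{Kr}, the {\em entropy} of $m$ is
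$$
\ent(m)=\mu(\Sigma)\,\ent\bigl(T_\Sigma,\mu/\mu(\Sigma)\bigr).
$$
It does not depend on the box of positive measure which is used, and it is the usual entropy of the flow when $m$ is a probability.

Gurevich's theorem extends as follows.

\begin{theo}\label{zero}
Let $S$ be a hyperbolic surface, and $m$ a conservative ergodic Radon measure on $T^1S$, invariant under the horocycle flow. If
$$
\liminf_{t\to+\infty}\inj(g^{-t}v)<\infty
$$
on a set of positive $m$-measure, then $\ent(m)=0$.
\end{theo}

The condition holds for radial vectors, and for rays which cross infinitely many closed geodesics of bounded length, as in \cite{Scha}. It holds for all vectors on a regular cover, other than $\HH$, of a compact surface.

Our main result is that, without this condition, the Liouville measure can be as random as possible.

\begin{theo}\label{main}
Every hyperbolic surface $S_*$ of finite area has a cover $S$ such that
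\begin{enumerate}
\item the horocycle flow on $T^1S$ is conservative and ergodic for the Liouville measure;
\item its first return map to some box is isomorphic to the Bernoulli shift of infinite entropy.
\end{enumerate}
\end{theo}

\begin{coro}\label{poisson}
On this surface, the horocycle flow is a measurable time change of the translation flow on the Poisson point process of $\R$.
\end{coro}

The group of $S$ can thus be taken inside $PSL(2,\Z)$, or inside any cocompact lattice. To our knowledge, this is the first example of a unipotent flow on a homogeneous space whose Haar measure has positive entropy. It is compatible with polynomial divergence because entropy is counted per return, and the returns are extremely rare.

One might hope to replace the hypothesis of Theorem \ref{zero} by a sufficiently slow growth of the injectivity radius along a sequence of times. This is impossible.

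\begin{theo}\label{slow}
Suppose that $S_*$ is compact, and let $f:\R_+\to\R_+^*$ tend to infinity. The surface of Theorem \ref{main} can be chosen so that, for Liouville almost every $v$,
$$
\liminf_{t\to+\infty}\ \inj(g^{-t}v)/f(t)=0 .
$$
\end{theo}

Section \ref{prel} collects the classical facts that we use. Theorems \ref{zero}, \ref{main} and \ref{slow} are then proved in this order, one per section. Section \ref{bern} does not depend on Section \ref{szero}.

\section{Preliminaries}\label{prel}

\subsection*{Hyperbolic geometry}

We identify $T^1\HH$ with $G=PSL(2,\R)$ and $T^1S$ with $\Gamma\backslash G$. The origin of the upper half-plane is $o=\sqrt{-1}$. Put
$$
a_t=\begin{pmatrix}e^{t/2}&0\\0&e^{-t/2}\end{pmatrix},\qquad
n_s=\begin{pmatrix}1&0\\s&1\end{pmatrix},\qquad
u_r=\begin{pmatrix}1&r\\0&1\end{pmatrix},
$$
and $AU=\{a_tu_r\}$. Then $g^tv=va_t$ and $h^sv=vn_s$. The horocycle of $v\in G$ is centred at $v^-=v\cdot0$.

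We write $(\xi,y)$ for the horocycle centred at $\xi\in\R$ with Euclidean diameter $y$. The flow runs through its points $z$ in the increasing order of $\operatorname{Re}\frac1{z-\xi}$. The group $G$ acts by
$$
\gamma(\xi,y)=(\gamma\xi,\gamma'(\xi)y)
$$
and preserves the measure $d\xi\,dy/y^2$ on horocycles. We normalise the Liouville measure to be its product with $ds$.

On a quotient of $G$ by a lattice, every nontrivial unipotent element is ergodic \cite{Mo}; in particular a lattice acts ergodically on the space of horocycles. On such a quotient, the image of a fixed arc $\{vu_r,\ r\in J\}$ by $g^{-t}$ equidistributes when $t\to+\infty$ \cite{KM}.

\subsection*{Sections and entropy}

A {\em box} is a set $vK$, where $K=\{a_tu_r,\ t\in I,\ r\in I'\}$ for two compact intervals $I,I'$ of positive length, and $b\mapsto vb$ is injective on $K$. Boundaries of subsets of a box are taken in the leaf $vAU$. A {\em section} is a finite union of boxes. An orbit visits a section at a discrete set of times.

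An invariant Radon measure $m$ is locally of the form $d\mu\,ds$. The transverse measure $\mu$ is finite on sections, and is preserved by first return maps wherever they are defined. If $m$ is conservative and ergodic and $\mu(\Sigma)>0$, then $T_\Sigma$ is an ergodic automorphism. Abramov's formula for induced maps \cite{Ab}, applied to the union of two boxes, shows that $\ent(m)$ is well defined.

The map $g^t$ conjugates the return maps to $\Sigma$ and $\Sigma a_t$, and multiplies the transverse Liouville measure by $e^{-t}$. So, when the Liouville measure is conservative and ergodic,
\begin{equation}\label{zeroinfty}
\text{its entropy is either $0$ or $\infty$.}
\end{equation}

\subsection*{Stationary processes}

Processes are stationary, with values in a finite alphabet unless otherwise stated. We write $Z_n\to Z$ when both the finite-dimensional distributions and the entropy of $Z_n$ converge to those of $Z$. The distance $\bar d(Z,Z')$ is the least probability of disagreement at time $0$ in a stationary coupling. Under convergence in distribution, $\bar d$ is lower semicontinuous and entropy is upper semicontinuous.

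A process $Z$ is {\em finitely determined} if $Z_n\to Z$ implies $\bar d(Z_n,Z)\to0$. We need three results of Ornstein's theory; see \cite{O2} and \cite[Chapter IV]{Sh}.
\begin{itemize}
\item[(O1)] A weak Bernoulli process is finitely determined \cite{FO}. This applies to any finite-valued function of the state of a countable Markov chain which is irreducible, aperiodic and positive recurrent, since such a chain converges to equilibrium in total variation.
\item[(O2)] A $\bar d$-limit of finitely determined processes is finitely determined, and a finitely determined process is isomorphic to a Bernoulli shift.
\item[(O3)] An automorphism generated by an increasing sequence of Bernoulli factors is Bernoulli, and all Bernoulli shifts of infinite entropy are isomorphic \cite{O1}.
\end{itemize}

An {\em edit} of a word is the insertion, deletion or substitution of one letter. For a given alphabet and $L$ large, there are at most $e^{\varphi(\eta)L}$ words of length $L$ within $\eta L$ edits of a given word, where $\varphi(\eta)\to0$ as $\eta\to0$. We keep the notation $\varphi$ throughout.

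\section{Proof of Theorem \ref{zero}}\label{szero}

A bounded loop met by the ray of $v$ moves a long arc of the horocycle of $v$ close to a geodesic translate of another arc. This mechanism underlies \cite{Sa,Scha,Be,LL}. Here it produces a long repetition in the itinerary of $v$, which positive entropy forbids.

\subsection*{Positive entropy forbids repetitions}

The following lemma is in the spirit of the return time theorem of Ornstein and Weiss \cite{OW}.

Let $\hat T$ be an ergodic automorphism of a probability space $(\hat\Sigma,\mu)$. Let $P$ and $P'$ be measurable maps from two subsets $\Sigma$ and $\Sigma'$ to the same finite alphabet, with $\mu(\Sigma)>0$, and let $T$ be the map induced on $\Sigma$. For an interval $J\subset\Z$, let $P_J(v)$ be the word formed by the letters $P(\hat T^jv)$, for those $j\in J$ with $\hat T^jv\in\Sigma$. Define $P'_J(v)$ in the same way.

\begin{lemm}\label{norep}
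Suppose that $\beta=\ent(T,P)>0$ and $\varphi(\eta)\le\beta/4$, and let $\varepsilon>0$. For almost every $v\in\Sigma$ and all large $k$, there are no disjoint intervals $J,J'\subset[-k,k]$ such that $P_J(v)$ has length $L\ge\varepsilon k$ and is within $\eta L$ edits of $P'_{J'}(v)$.
\end{lemm}

\begin{proof}
We may assume that $J$ starts with a visit to $\Sigma$. Let $Q$ be the finite partition generated by $\Sigma,\Sigma',P,P'$, and let $Q_J(v)$ be the atom of $\bigvee_{j\in J}\hat T^{-j}Q$ which contains $v$. Let $\cF_J$ be generated either by all the $Q$-coordinates to the left of $J$, or by all those to the right. For almost every $v$, uniformly in $J\subset[-k,k]$,
$$
-\log\mu(Q_J(v)\mid\cF_J)=|J|\ent(\hat T,Q)+o(k),\qquad
-\log\mu(Q_J(v))=|J|\ent(\hat T,Q)+o(k).
$$
The first estimate is Birkhoff's theorem. The second is the Shannon--McMillan--Breiman theorem, and its usual proof gives the uniformity. Indeed, let $\iota_n$ be the information of $Q$ given the $n$ preceding coordinates, and $\iota^*_n=\sup_{l\ge n}|\iota_l-\iota_\infty|$. Then $\iota_0^*$ is integrable and $\int\iota_n^*\,d\mu\to0$. When $\cF_J$ is on the left, the two left-hand sides differ by at most
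$\sum_{|j|\le k}\iota_n^*(\hat T^jv)+n\max_{|j|\le k}\iota_0^*(\hat T^jv)$, for every $n$.

Let $\mathcal U_L$ be the set of words of length $L$ whose probability for the process $(T,P)$ is at most $e^{-\beta L/2}$. Apply the two estimates to $(\hat T,Q)$, and the second one to $(T,P)$. Almost surely, for large $k$ and every $J$ with $L\ge\varepsilon k$, we obtain
\begin{equation}\label{typical}
\mu(Q_J(v)\mid\cF_J)\le e^{\varepsilon\beta k/8}\mu(Q_J(v))\quad\text{and}\quad P_J(v)\in\mathcal U_L .
\end{equation}

Fix $k,J,J',L$, and take $\cF_J$ on the side of $J'$. The words of $\mathcal U_L$ within $\eta L$ edits of $P'_{J'}(v)$ form an $\cF_J$-measurable family with at most $e^{\beta L/4}$ elements. The atoms $Q_J$ which start with a visit to $\Sigma$ and spell a given word of $\mathcal U_L$ have total measure at most $e^{-\beta L/2}$. So the repetition occurs together with (\ref{typical}) with probability at most $e^{\varepsilon\beta k/8-\beta L/4}\le e^{-\varepsilon\beta k/8}$. There are $O(k^5)$ choices of $J,J',L$, and the Borel--Cantelli lemma applies.
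\end{proof}

\subsection*{Bounded loops produce repetitions}

The hypothesis of Theorem \ref{zero} is invariant under the horocycle flow, so it holds almost everywhere. Suppose that $\ent(m)>0$.

Then $m$ is not carried by a single orbit, which would be periodic by conservativity. It follows that, almost surely, $v^-$ is not fixed by a nontrivial element of $\Gamma$. Indeed there are countably many such fixed points, and the horocycles of $S$ centred at one of them are parametrised by a line or a circle. An ergodic measure which charges them sits on one orbit.

\medskip
$\bullet$ Choose a box $\Sigma$ of positive measure, with return map $T$, and a finite partition $P$ of $\Sigma$ whose cells have $\mu$-null boundary, such that $\beta=\ent(T,P)>0$. Fix $\eta>0$ with $\varphi(\eta)\le\beta/4$. Let $\Sigma^+$ be a slightly larger box. Take a neighbourhood $O$ of the identity in $AU$ so small that
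$$
\partial=\{w:\ wO\text{ meets a cell of $P$ without being contained in it}\}
$$
lies in $\Sigma^+$ and satisfies $\mu(\partial)<\eta\mu(\Sigma)/2$.

\medskip
$\bullet$ For almost every $v\in\Sigma$ there are $t_n\to+\infty$ and $\gamma_n\in G\setminus\{1\}$ such that $v\gamma_n=v$ and $a_{t_n}\gamma_na_{-t_n}$ is bounded. Write $\gamma_n=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$, omitting the index. Then $a$ and $d$ are bounded, and $b\to0$. If $c$ were bounded along a subsequence, discreteness would give $b=0$ for some $n$, and $v^-$ would be a fixed point. Hence $|c|\to\infty$.

As $\gamma_n$ is not elliptic, we may assume $a+d\ge2$. Replacing $\gamma_n$ by its inverse, we may also assume $a\ge d$. There is then a constant $K$ such that $1\le a\le K$ for all $n$, for $v$ in a subset of $\Sigma$ of positive measure. We work on this subset.

A multiplication of matrices gives $\gamma_nn_s=n_{\psi(s)}p(s)$, where
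$$
\psi(s)=\frac{c+ds}{a+bs},\qquad p(s)=\begin{pmatrix}a+bs&b\\0&(a+bs)^{-1}\end{pmatrix}.
$$
Therefore $h^sv=(h^{\psi(s)}v)\,p(s)$. Let $I_0$ be the interval with endpoints $0$ and $c/a$. On $I_0$, the function $a+bs$ varies linearly from $a$ to $a+d-1/a$, so it stays in $[1,2K]$. Thus $\psi$ is increasing on $I_0$, and since $\psi(0)=c/a$, it maps $I_0$ onto an adjacent interval.

\medskip
$\bullet$ Cut $I_0$ into $M$ equal intervals. We can choose $M$ and a finite set $\Theta\subset\R$, depending only on $K$ and $O$, with the following property for large $n$: on each of these intervals, each of $p(s)$ and $p(s)^{-1}$ stays in a set $Oa_\tau$ with $\tau\in\Theta$. So $I_0\cup\psi(I_0)$ is tiled by $2M$ half-open intervals, matched in pairs. If $I$ is any one of them and $I'$ is its partner, there are $\tau\in\Theta$ and an increasing bijection $s\mapsto s'$ from $I$ to $I'$ such that
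\begin{equation}\label{copy}
h^{s'}v\in(h^sv)\,O\,a_\tau .
\end{equation}

Put $\hat\Sigma=\Sigma^+\cup\bigcup_{\tau\in\Theta}\Sigma a_\tau$, and label $\Sigma a_\tau$ by $P'(w)=P(wa_{-\tau})$. Let $k$ be the number of visits of $v$ to $\hat\Sigma$ during $I_0\cup\psi(I_0)$. This interval has an endpoint at $0$, and $k\to\infty$ with $n$. By the ergodic theorem, a definite proportion of these visits are in $\Sigma$. So one of the $2M$ intervals, say $I$, contains $L\ge\varepsilon k$ visits to $\Sigma$, where $\varepsilon>0$ does not depend on $n$ or $v$. By the ergodic theorem again, $I$ contains at most $\eta L/2+o(k)<\eta L$ visits to $\partial$.

Let $s\in I$ with $h^sv\notin\partial$. By (\ref{copy}), $h^sv\in\Sigma$ if and only if $h^{s'}v\in\Sigma a_\tau$, and then the two labels agree. The word read on $\Sigma$ during $I$ is therefore within $\eta L$ edits of the word read on $\Sigma a_\tau$ during $I'$. As $\Theta$ is finite, this contradicts Lemma \ref{norep}, and Theorem \ref{zero} is proved.

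\section{A Bernoulli cross-section}\label{bern}

We now prove Theorem \ref{main}. From here on, $m$ is the Liouville measure and $S_*=\Gamma_*\backslash\HH$ is fixed.

On a surface with funnels, almost every horocycle visits a box finitely many times, and so spells a finite word. We shall partly close the funnels, very far away, so that the new horocycles spell long concatenations of almost independent old words. Then we repeat the operation.

This is a geometric form of independent cutting and stacking \cite{Sh}. Cutting and stacking was used by Arnoux, Ornstein and Weiss \cite{AOW} to build smooth flows on open surfaces. Here the flow is imposed and the gluings must be isometries, so we cannot decide which horocycle follows which. We only control the directions in which they cross the old surface, and not the depths. The directions are made independent by a random gluing, as in the random surfaces of Brooks and Makover \cite{BM}. The depths are made independent by inserting many empty planes, following R\'enyi's principle that a heavily thinned point process is nearly Poisson. Benjamini and Kozma \cite{BK} also mix the distant spheres of a tree, in order to build Liouville graphs.

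\subsection*{Concatenations of words}

Let $X=(X_k)_{k\in\Z}$ be a stationary ergodic sequence of finite words, possibly empty, with $0<\E|X_0|<\infty$. Write the words one after the other, and make the result stationary by means of the tower of height $|X_0|$. This gives an ergodic process $Z[X]$. The law of the infinite word $X_1X_2\cdots$ is absolutely continuous with respect to the one-sided law of $Z[X]$.

If the $X_k$ are independent, with law proportional to a finite measure $\nu$, we write $Z(\nu)$. The mass of the empty word is irrelevant. The process $Z(\nu)$ is a function of the Markov chain (current word, position in that word). So (O1) gives:
\begin{equation}\label{fd}
\text{if $\nu$ charges a word of length $1$, then $Z(\nu)$ is finitely determined.}
\end{equation}
Put $\|\nu\|=\sum_\omega|\nu(\omega)|$ and $\|\nu\|_*=\sum_\omega(1+|\omega|)|\nu(\omega)|$.

\begin{lemm}\label{concat}
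Let $\lambda$ be a probability on words, with positive and finite mean length. Let $X^n$ be sequences as above, with marginals $\lambda_n$. Suppose that
$$
\|\lambda_n-\lambda\|_*\to0\qquad\text{and}\qquad
\E\,\bigl\|\operatorname{Law}(X_1^n\mid X^n_k,\ k\le0)-\lambda\bigr\|\to0 .
$$
Then $Z[X^n]\to Z(\lambda)$. In particular, $\|\nu_n-\nu\|_*\to0$ implies $Z(\nu_n)\to Z(\nu)$.
\end{lemm}

\begin{proof}
Omit the index $n$. Using an independent source of randomness for each $k$, choose $X'_k$ so that, given $(X_l)_{l<k}$, the pair $(X_k,X_k')$ is a maximal coupling of the conditional law of $X_k$ with $\lambda$. The $X_k'$ are independent with law $\lambda$. The pair $(X,X')$ is ergodic, as a factor of the product of $X$ with a Bernoulli shift.

The probability of $X_0\neq X_0'$ tends to $0$, and the lengths are uniformly integrable. Hence $\E[(|X_0|+|X_0'|)\mathbf 1_{X_0\ne X_0'}]\to0$. Let $\eta>0$ and let $n$ be large. By the ergodic theorem, almost surely, for large $L$ the prefixes of length $L$ of $X_1X_2\cdots$ and $X_1'X_2'\cdots$ are within $\eta L$ edits of each other.

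It follows that the frequencies of any block of length $l$ differ by $O(l\eta)$. By the Shannon--McMillan--Breiman theorem, the first prefix eventually lies in a deterministic set of at most $e^{(\ent Z[X]+\eta)L}$ words. The second one then lies in a set at most $e^{\varphi(\eta)L}$ times larger. The same theorem gives $\ent Z(\lambda)\le\ent Z[X]+\eta+\varphi(\eta)$, and the two processes can be exchanged.
\end{proof}

\subsection*{Lines and surgeries}

Call a cover $S=\Gamma\backslash\HH$ of $S_*$ {\em admissible} if $\Gamma\subset\Gamma_*$ is convex cocompact of infinite covolume. The trivial group is allowed. The domain of discontinuity $\Omega\subset\partial\HH$ then has full Lebesgue measure, $\Gamma$ acts freely and properly on $\HH\cup\Omega$, and the quotient $\bar S$ is a compact surface with boundary.

A {\em line} of $S$ is a horocycle centred in $\Omega$, taken modulo $\Gamma$. Lines carry the measure $d\xi\,dy/y^2$. A {\em labelled section} is a section $\Sigma$ together with a finite partition whose cells have null boundary. By properness, each line visits $\Sigma$ finitely many times, and the labels of these visits spell its {\em word}. The word is constant near any line which avoids the boundaries of the cells, hence near almost every line.

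For a nonempty word $\omega$, let $\nu(\omega)$ be the measure of the lines which spell $\omega$. We call $\nu$ the {\em word measure}. It satisfies
\begin{equation}\label{mass}
\sum_\omega|\omega|\,\nu(\omega)=\mu(\Sigma),
\end{equation}
and $\|\nu\|$ is the measure of the points of $\Sigma$ which never return to $\Sigma$. One samples $Z(\nu)$ by choosing a point of $\Sigma$ according to $\mu$, reading the labels of its visits until the last one, and continuing with independent words.

\medskip
A {\em surgery} on $S$ is the following operation. Take the disjoint union of $S$ and finitely many copies of $\HH$. Remove finitely many embedded open half-planes, whose closures in the compactification are pairwise disjoint. Glue their boundary geodesics in pairs, by isometries compatible with the orientation and with the projection to $S_*$. Keep the component $S'$ which contains what is left of $S$.

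The compactification of $S'$ is a compact surface with nonempty boundary, locally modelled on $\HH\cup\partial\HH$. So $S'$ is complete, convex cocompact and of infinite area. Its projection to $S_*$ is a local isometry, hence a covering. Thus $S'$ is admissible, and its group contains $\Gamma$.

The surgery is {\em outside} a compact set $C\subset S$ if the closed half-planes miss $C$. The covering $S\to S'$ is then injective on $C$, and a section lying over $C$ is also a section of $T^1S'$.

Since (\ref{mass}) holds on both surfaces, we shall not have to find all the visits of a new line. It is enough to find visits which account for the whole mass.

\begin{lemm}\label{scheffe}
Let $S^k$ be obtained from $S$ by surgeries outside $C$, and let $\nu^k$ be the word measure on $S^k$ of a labelled section $\Sigma$ lying over $C$. On each line of $S^k$, select measurably some of the visits to $\Sigma$, and let $\tilde\nu^k$ be the distribution of the nonempty words which they spell. Suppose that $\liminf\tilde\nu^k(\omega)\ge\nu'(\omega)$ for each nonempty $\omega$, where $\sum|\omega|\nu'(\omega)=\mu(\Sigma)$. Then $\|\nu^k-\nu'\|_*\to0$.
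\end{lemm}

\begin{proof}
By Fatou's lemma and (\ref{mass}), the $\mu$-measure of the visits which are not selected tends to $0$. So does the measure of the lines which contain one. Hence $\liminf\nu^k(\omega)\ge\nu'(\omega)$. The measures $|\omega|\nu^k(\omega)$ and $|\omega|\nu'(\omega)$ have the same mass, and Scheff\'e's lemma concludes.
\end{proof}

The main step is the following.

\begin{prop}\label{step}
Let $S$ be admissible, let $C\subset S$ be compact, and take finitely many labelled sections lying over $C$. There is a sequence of surfaces $S^k$, obtained from $S$ by surgeries outside $C$, such that for each of these sections the word measures $\nu$ on $S$ and $\nu^k$ on $S^k$ satisfy:
\begin{itemize}
\item[(a)] $\|\nu^k\|\to0$;
\item[(b)] $Z(\nu^k)\to Z(\nu)$;
\item[(c)] if $\nu(\omega)>0$, then $\nu^k(\omega)>0$ for all large $k$.
\end{itemize}
\end{prop}

We first obtain these properties in a probabilistic model, and then approximate the model by surgeries.

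\subsection*{A model}

Choose $q_0$ closed arcs of $\Omega$ which together form a fundamental domain for $\Gamma$ in $\Omega$. Write them as $\chi_i[i,i+1]$, with $\chi_i\in G$ and $0\le i<q_0$. For $x\in[i,i+1)$, let $W(x,y)$ be the word of the line $\chi_i(x,y)$. For $x\ge q_0$, let $W(x,y)$ be empty. On nonempty words, $\nu$ is the image of $dx\,dy/y^2$ by $W$. By properness there is $y_0>0$, common to our sections, such that $W(x,y)$ is empty for $y<y_0$.

For $0<\rho\le1/2$, let $\Delta_\rho$ be the Hecke group generated by
$$
u(z)=z+1\qquad\text{and}\qquad\sigma(z)=-\rho^2/z .
$$
It is discrete and isomorphic to $\Z*\Z/2$, and the stabiliser of $\infty$ is $\langle u\rangle$. For $\rho=1/2$ it is a lattice. For $\rho<1/2$, the translates of the interval $(\rho,1-\rho)$ are disjoint and cover almost all of $\R$. In all cases, $\delta\mapsto\delta\infty$ is a bijection onto $\Delta_\rho\infty$ from the set $\cC$ of formal products
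$$
\delta=u^{k_1}\sigma\,u^{k_2}\sigma\cdots u^{k_r}\sigma,\qquad r\ge0,\quad k_1\in\Z,\quad k_2,\dots,k_r\in\Z\setminus\{0\}.
$$

Let $\ell=(\xi,y)$ be a horocycle with $\xi\notin\Delta_\rho\infty$, and let $y_\delta$ be the diameter of $\delta^{-1}\ell$. The {\em list} of $\ell$ consists of the $\delta\in\cC$ with $y_\delta\ge y_0$, arranged in the increasing order of $1/(\delta\infty-\xi)$. This is the cyclic order of $\partial\HH$ cut at $\xi$, so lists are equivariant under $\Delta_\rho$.

Let $\Xi=(\R/\Z)\times[y_0,\infty)$ be the space of horocycles of diameter at least $y_0$, modulo $u$. Its measure is $1/y_0$. When $\rho<1/2$, the map
\begin{equation}\label{unfold}
(\ell,\delta)\longmapsto\delta^{-1}\ell
\end{equation}
identifies the pairs (horocycle centred in $(\rho,1-\rho)$, element of its list) with $\Xi$, up to a null set, and it preserves the measures. In particular, almost every list is finite.

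Now let $\rho<1/2$, and let $q>q_0$ be an integer. Take $\ell$ centred in $(\rho,1-\rho)$ according to the measure $q\,d\xi\,dy/y^2$, and independent {\em marks} $M_\delta$, $\delta\in\cC$, uniform in $[0,q]$. Concatenate the words $W(M_\delta,y_\delta)$ along the list of $\ell$. Let $\nu_{q,\rho}$ be the resulting measure on nonempty words. By (\ref{unfold}),
\begin{equation}\label{modelmass}
\sum_\omega|\omega|\,\nu_{q,\rho}(\omega)=\int_0^q\!\!\int_{y_0}^\infty|W(x,y)|\,\frac{dy\,dx}{y^2}=\mu(\Sigma).
\end{equation}
Moreover,
\begin{equation}\label{support}
\nu(\omega)>0\quad\Longrightarrow\quad\nu_{q,\rho}(\omega)>0 .
\end{equation}
Indeed, with positive measure some element of the list contributes $\omega$, and the finitely many others have marks larger than $q_0$.

\begin{lemm}\label{model}
If $q\to\infty$, and $\rho=\rho(q)<1/2$ tends to $1/2$ fast enough, then $\|\nu_{q,\rho}\|\to0$ and $Z(\nu_{q,\rho})\to Z(\nu)$.
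\end{lemm}

\begin{proof}
The list of $\ell\in\Xi$ contains the identity. If the identity has a successor $\delta$, put $\Phi_\rho(\ell)=\delta^{-1}\ell$. This is a partially defined, injective, measure-preserving map of $\Xi$. For $\rho=1/2$, it is an analogue of the return map studied in \cite{AC}.

\medskip
$\bullet$ We first check that lists are locally finite, uniformly in $\rho\le1/2$. Let $c_r$ be the lower left entry of $\delta=u^{k_1}\sigma\cdots u^{k_r}\sigma$. Then
$$
c_0=0,\qquad c_1=1/\rho,\qquad c_{r+1}=k_{r+1}c_r/\rho-c_{r-1}\quad(r\ge1).
$$
By induction, $|c_{r+1}|\ge|c_r|+2$ and $|c_r|\ge\max(r,|k_2|,\dots,|k_r|)$. For $r\ge1$ we also have
$$
|\delta\infty-k_1|\le\rho\qquad\text{and}\qquad y_\delta=\frac{y}{c_r^2(\delta\infty-\xi)^2}.
$$
So the conditions $y_\delta\ge y_0$ and $|\delta\infty-\xi|^{-1}\le L$ bound both $|c_r|$ and $|\delta\infty-\xi|$. They confine $\delta$ to a finite set which depends on $\ell$ and $L$, but not on $\rho$.

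\medskip
$\bullet$ It follows that the orbits of $\Phi=\Phi_{1/2}$ are the traces on $\Xi$ of the orbits of the lattice $\Delta_{1/2}$, which acts ergodically. The set of points without successor meets each orbit at most once, so it is null. The same is true for predecessors. Thus $\Phi$ is an ergodic automorphism of $\Xi$.

For each $\delta$, the quantities $\delta\infty$ and $y_\delta$ are continuous in $\rho$. For almost every $\ell$, no $y_\delta$ equals $y_0$ at $\rho=1/2$. By uniform local finiteness, for almost every $\ell$ and each $k\ge1$, the point $\Phi_\rho^k\ell$ is defined for $\rho$ close to $1/2$ and tends to $\Phi^k\ell$. This has two consequences. First, by (\ref{unfold}), $\|\nu_{q,\rho}\|$ is at most $q$ times the measure of the set where $\Phi_\rho$ is undefined, so
\begin{equation}\label{long}
\lim_{\rho\to1/2}\|\nu_{q,\rho}\|=0\quad\text{for each }q .
\end{equation}
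Second, $F\circ\Phi_\rho^k\to F\circ\Phi^k$ in measure for every measurable function $F$, by Lusin's theorem, since all these maps preserve the measure.

\medskip
$\bullet$ Let $\rho<1/2$. Choose independently horocycles centred in $(\rho,1-\rho)$ with nonempty list, and concatenate their sequences of diameters $y_\delta$. This gives a stationary ergodic real-valued process $(Y_k)_{k\in\Z}$. By (\ref{unfold}), its state at time $0$ is a random point $\ell$ of $\Xi$, with the normalised measure, and $Y_k$ is the diameter of $\Phi_\rho^k\ell$ whenever this point is defined.

Add independent marks $M_k$, uniform in $[0,q]$. Keep only the indices $k$ with $M_k<q_0$; each is kept with probability $p=q_0/q$. Condition on the index $0$ being kept, and let $X$ be the sequence of the words $W(M_k,Y_k)$ at the kept indices. It is stationary and ergodic, because it comes from an induced map of the product of $Y$ with a Bernoulli shift. The discarded words are empty, so $Z[X]=Z(\nu_{q,\rho})$.

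Let $\kappa(y)$ be the law of $W(M,y)$ for $M$ uniform in $[0,q_0]$. The marginal of $X$ is
$$
\lambda=y_0\int_{y_0}^\infty\kappa(y)\,\frac{dy}{y^2}.
$$
It does not depend on $q$ or $\rho$. It equals $(y_0/q_0)\nu$ on nonempty words, so $Z(\lambda)=Z(\nu)$.

Given all of $Y$ and the marks $M_k$ with $k\le0$, the law of $X_1$ is $\sum_{k\ge1}p(1-p)^{k-1}\kappa(Y_k)$. By convexity,
$$
\E\,\bigl\|\operatorname{Law}(X_1\mid X_k,\ k\le0)-\lambda\bigr\|\le
\E\,\Bigl\|\sum_{k\ge1}p(1-p)^{k-1}\kappa(Y_k)-\lambda\Bigr\| .
$$
When $\rho\to1/2$ with $q$ fixed, the right-hand side tends to the same expression with $Y_k$ replaced by the diameter of $\Phi^k\ell$. This is an Abel mean along an orbit of the ergodic map $\Phi$. When $q\to\infty$, the mean converges to $\lambda$ almost surely on each word, hence in norm by Scheff\'e's lemma. We conclude with Lemma \ref{concat} and (\ref{long}).
\end{proof}

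\subsection*{Realising the model}

Fix $q>q_0$ and $\rho<1/2$. Add to $S$ a copy of $\HH$ for each $i$ with $q_0\le i<q$, and put $\chi_i=1$ for these indices. For $0\le i<q$, {\em chart $i$} is the map $\chi_i$ followed by the projection to $S$ if $i<q_0$, and to the $i$-th copy of $\HH$ otherwise.

Let $N$ be a large integer. For $iN\le j<(i+1)N$, put
$$
A_j(z)=\frac{z+j+1/2}{N},\qquad v_j=\chi_iA_j\in G,\qquad\bar v_j=\Gamma_*v_j\in T^1S_* .
$$
{\em Coordinate $j$} is chart $i$ composed with $A_j$. Note that $v_{j+k}=v_ju^k$ when $j$ and $j+k$ belong to the same chart.

We are going to pair the indices by an involution $j\mapsto j^*$. For $\delta=u^{k_1}\sigma\cdots u^{k_r}\sigma\in\cC$, put
$$
j\cdot\delta=(\cdots((j+k_1)^*+k_2)^*\cdots+k_r)^* .
$$
It is defined when each addition stays in the same chart and each star is defined.

\begin{lemm}\label{matching}
For each $N$, one can choose an involution $j\mapsto j^*$ without fixed point on a subset of $\{0,\dots,qN-1\}$, and elements $\sigma_j\in G$ with $\bar v_{j^*}=\bar v_j\sigma_j$ and $\sigma_{j^*}=\sigma_j^{-1}$, so that when $N\to\infty$:
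\begin{enumerate}
\item $\sigma_j\to\sigma$ uniformly in $j$;
\item for $j$ uniform in $\{0,\dots,qN-1\}$, each $j\cdot\delta$ is defined with probability tending to $1$, and the family $(j\cdot\delta/N)_{\delta\in\cC}$ converges in law to independent uniform variables in $[0,q]$.
\end{enumerate}
\end{lemm}

\begin{proof}
We first show that the points $(j/N,\bar v_j)$ equidistribute in $[0,q]\times T^1S_*$. Let $J$ be a subinterval of some $[i,i+1]$. The arcs $\{\bar v_ju_r,\ 0\le r\le1\}$ with $j/N\in J$ form, up to negligible ends, the image of a fixed arc by $g^{-\log N}$. So they equidistribute. Hence the empirical measures of these $\bar v_j$ are tight, and any limit is a $u$-invariant probability whose average under $u_r$, $0\le r\le1$, is the Haar measure. The Haar measure is ergodic for $u$, hence extremal, so it equals this limit.

Right multiplication by $\sigma$ is a measure-preserving involution of $T^1S_*$. It has no fixed point, as $\Gamma_*$ has no torsion. Fix $\eta>0$. Choose finitely many disjoint sets $E_1,E_1\sigma,\dots,E_l,E_l\sigma$, with positive measure and null boundary, which cover a proportion more than $1-\eta$ of $T^1S_*$. Take them so small that any $w\in E_a$ and $w'\in E_a\sigma$ satisfy $w'=w\sigma'$, with $\sigma'$ and $\sigma'^{-1}$ both $\eta$-close to $\sigma$.

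The indices $j$ with $\bar v_j\in E_a$, and those with $\bar v_j\in E_a\sigma$, form two {\em classes}. After discarding $o(N)$ indices, they have the same size. Match them by a uniform random bijection, independently for each $a$.

Let $F\subset\cC$ be finite and closed under taking initial segments. Choose two independent uniform indices $j,j'$, and reveal the values $j\cdot\delta$ and $j'\cdot\delta$, $\delta\in F$, one at a time. Each step asks for the partner of an index $j\cdot\delta+k$ or $j'\cdot\delta+k$, where $k\ne0$ unless $\delta=1$. These indices are injective functions of $j$ or of $j'$. So the probability that one of them leaves its chart or lies in no class is at most $2|F|\eta+o(1)$.

Suppose that the index is in a class, and that its partner has not yet been revealed. This partner is uniform among the unused indices of the opposite class. By the first paragraph, after division by $N$ it is asymptotically uniform in $[0,q]$, whatever was revealed before. In particular, with probability tending to $1$, it is farther than any given constant from $j$, $j'$ and the earlier values. This ensures that the later steps also ask for partners which have not been revealed.

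Let $\phi$ be continuous on $[0,q]^F$ with $|\phi|\le1$, and consider the average over $j$ of $\phi\bigl((j\cdot\delta/N)_{\delta\in F}\bigr)$, undefined terms being counted as $0$. We have computed its first two moments with respect to the random matching: the mean square of its difference with the mean of $\phi$ is $O(|F|\eta)+o(1)$. Apply Chebyshev's inequality. Then let $\eta\to0$ slowly with $N$, while $F$ exhausts $\cC$ and $\phi$ runs through countable dense families. This gives the required involutions.
\end{proof}

Let $D=\{z\in\HH,\ |z|<\rho\}$, so that $\sigma(\HH\setminus\bar D)=D$. For each pair $j<j^*$, remove $D$ in coordinate $j^*$, remove $\sigma_j(\HH\setminus\bar D)$ in coordinate $j$, and glue the boundaries by $\sigma_j$.

For large $N$, each of these half-planes has its closure in $\{|z|<1/2\}$ in its own coordinate. Since the arcs $\chi_i[i,i+1]$, $i<q_0$, form a fundamental domain, the half-planes are embedded and have disjoint closures. They miss $C$ when $N$ is large. The relation $\bar v_{j^*}=\bar v_j\sigma_j$ says that the gluing is compatible with the projection to $S_*$. So this is a surgery outside $C$. Let $\nu_N$ be the new word measure.

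\begin{lemm}\label{realise}
When $N\to\infty$, we have $\|\nu_N-\nu_{q,\rho}\|_*\to0$.
\end{lemm}

\begin{proof}
We may keep all the components of the glued surface, as the others carry only empty words. For $\ell=(\xi,y)$ with $\xi\in(\rho,1-\rho)$, let $\ell_j$ be the line which, near its centre, is $(\xi,Ny)$ in coordinate $j$. It is defined when $j+1$ is in the chart of $j$ and the centre has not been removed. For fixed $\xi$ and large $N$, this excludes only $q$ values of $j$.

Distinct pairs $(j,\ell)$ give distinct lines. In the chart, $\ell_j$ is $(A_j\xi,y)$, so the measure on these lines is $N^{-1}\sum_jd\xi\,dy/y^2$. This is the product of the uniform law of $j$ with $q\,d\xi\,dy/y^2$.

Fix $\ell$ with a finite list. The universal cover of the glued surface is a tree of {\em pieces}. Each piece is the universal cover of $S$, or a copy of $\HH$, with the lifts of the half-planes removed. Develop it in coordinate $j$. If $j\cdot\delta$ is defined, then $\delta$ describes a path without backtracking in this tree: cross the side $j+k_1$, then the side $(j+k_1)^*+k_2$, and so on. So distinct elements $\delta$ lead to distinct pieces.

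The change from coordinate $j\cdot\delta$ of the piece $\delta$ to coordinate $j$ is an isometry $\delta_j$. It is obtained from $\delta$ by replacing each $\sigma$ with the corresponding $\sigma_{j'}$, so $\delta_j\to\delta$ uniformly in $j$. In the chart of that piece, the lifted horocycle is therefore
$$
A_{j\cdot\delta}\,\delta_j^{-1}(\xi,Ny)=\bigl(j\cdot\delta/N+O(1/N),\ y_\delta+o(1)\bigr).
$$
No lift of $\Sigma$ has been removed from the piece. So the visits made in it spell the value of $W$ at this point, except for the $O(1)$ values of $j$ for which the centre falls outside the interval of the chart. Recall that $W$ is locally constant almost everywhere. By Lemma \ref{matching}, for almost every $\ell$, the words spelt in the pieces of its list converge jointly in law to the words $W(M_\delta,y_\delta)$.

It remains to find their order. In the chart of the piece $\delta$, the visits lie on horocycles of bounded diameter, centred in a compact arc of $\Omega$. By properness, they lie in a compact subset of $\HH$ which does not depend on $N$ or $j$. In coordinate $j\cdot\delta$ they thus tend to $\infty$, and in coordinate $j$ they tend to $\delta\infty$. The flow follows the order of $\operatorname{Re}\frac1{z-\xi}$. So for large $N$ the visits come piece after piece, in the order of the list.

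On $\ell_j$, select the visits made in the pieces of the list of $\ell$, when these are all defined. Select nothing on the other lines. Fatou's lemma in the variable $\ell$ gives $\liminf\tilde\nu_N(\omega)\ge\nu_{q,\rho}(\omega)$. We conclude with (\ref{modelmass}) and Lemma \ref{scheffe}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{step}]
Let $q\to\infty$, choose $\rho(q)$ by Lemma \ref{model}, and then choose $N(q)$ large enough. Properties (a) and (b) follow from Lemmas \ref{model}, \ref{realise} and \ref{concat}. For (c), enumerate the words charged by $\nu$, and use (\ref{support}) and Lemma \ref{realise} to ensure that the first $q$ of them remain charged. The surgeries do not depend on the labelled section, so these choices can be made for finitely many sections at once.
\end{proof}

\subsection*{Proof of Theorem \ref{main}}

Start with $S_0=\HH$ and any box $\Sigma\subset T^1\HH$. Let $(P_n)_{n\ge0}$ be finer and finer partitions of $\Sigma$ into rectangles, with diameters tending to $0$ and $P_0$ nontrivial. Each horocycle of $\HH$ meets $\Sigma$ at most once.

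We construct admissible surfaces $S_n=\Gamma_n\backslash\HH$ and closed balls $C_n=B(o,R_n)\subset S_n$. The radii increase, $R_n\ge n+3$, and $\Sigma$ lies over $C_0$. The surface $S_{n+1}$ is obtained from $S_n$ by a surgery outside $C_n$. Write $Z_n(P)$ for the process $Z(\nu)$, where $\nu$ is the word measure of $(\Sigma,P)$ on $S_n$. Thus $Z_0(P_0)$ is an independent process, of entropy $\beta>0$. We require:
\begin{itemize}
\item[(i)] the lines of $S_n$ which meet $\Sigma$ exactly once have positive measure, and $\ent Z_n(P_0)>\beta/2$;
\item[(ii)] $\bar d\bigl(Z_{n+1}(P_n),Z_n(P_n)\bigr)<2^{-n}$;
\item[(iii)] for $n\ge1$, outside a set of $\mu$-measure less than $1/n$, each point of $\Sigma$ returns to $\Sigma$ without leaving $C_n$;
\item[(iv)] for $n\ge1$, outside a set of $m$-measure less than $1/n$, each vector based in $B(o,n)$ reaches $\Sigma$, in positive or negative time, without leaving $C_n$.
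\end{itemize}

$\bullet$ Suppose that $S_n$ and $C_n$ are constructed. Choose a section $\Sigma'\supset\Sigma$ over $C_n$ such that every vector based in $B(o,n+1)$ is within time $1$ of $\Sigma'$. Label it by the two cells $\Sigma$ and $\Sigma'\setminus\Sigma$. Apply Proposition \ref{step} to this labelled section, to $(\Sigma,P_0)$ and to $(\Sigma,P_n)$, and let $S_{n+1}=S^k$ for a large $k$.

Property (i) follows from (b) and (c). Property (ii) follows from (b) and (\ref{fd}). By (a), the points of $\Sigma$ which do not return have arbitrarily small measure.

Let now $\nu$ and $\nu^k$ be the word measures of $\Sigma'$. For every $L$, the points of $\Sigma'$ whose orbit misses $\Sigma$ have measure at most
$$
L\|\nu^k\|+\mu(\Sigma')\,\mathbb P\bigl(\text{the first $L$ letters of $Z(\nu^k)$ are all $\Sigma'\setminus\Sigma$}\bigr).
$$
The corresponding probability for the ergodic process $Z(\nu)$ is small when $L$ is large. So this measure tends to $0$ with $k$, by (a) and (b). The same is then true of the measure of the vectors based in $B(o,n+1)$ whose orbit misses $\Sigma$. Having fixed $k$, we obtain (iii) and (iv) by taking $R_{n+1}$ large.

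\medskip
$\bullet$ Put $\Gamma=\bigcup_n\Gamma_n\subset\Gamma_*$ and $S=\Gamma\backslash\HH$. The covering $S_n\to S_{n'}$ is injective on $C_n$ for every $n'>n$, hence so is the covering $S_n\to S$. It identifies $C_n$ with the ball of radius $R_n$ in $S$. So (iii) and (iv) hold in $S$.

By (iii), the first return map $T$ to $\Sigma$ in $T^1S$ is defined almost everywhere. It is injective and preserves a finite measure, so it is an automorphism. By (iv), almost every orbit of $T^1S$ meets $\Sigma$. The horocycle flow is therefore a special flow over $T$, and it is conservative.

By (iii) again, the first $L$ returns of a point of $\Sigma$ are the same in $S_n$ and in $S$, outside a set of measure $L/n$. So for each $k$, the process $Z_n(P_k)$ converges in distribution to $(T,P_k)$ when $n\to\infty$. For $n\ge k$, the partition $P_k$ is coarser than $P_n$, so (ii) also holds with $P_k$ in place of $P_n$. By lower semicontinuity,
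$$
\bar d\bigl((T,P_k),Z_n(P_k)\bigr)\le2^{1-n}.
$$
The processes $Z_n(P_k)$ are finitely determined, by (i) and (\ref{fd}). By (O2) and (O3), $T$ is a Bernoulli shift. In particular it is ergodic, and so is the horocycle flow.

Finally, upper semicontinuity of entropy and (i) give $\ent(T,P_0)\ge\beta/2>0$. By (\ref{zeroinfty}), the entropy of $T$ is infinite. Theorem \ref{main} is proved.

\begin{proof}[Proof of Corollary \ref{poisson}]
By (O3), there is a measurable function $r$ on $\Sigma$ such that the variables $r\circ T^n$, $n\in\Z$, are independent, exponentially distributed, and generate the $\sigma$-algebra. The special flow over $T$ with roof $r$ is the translation flow on the Poisson process. It is obtained from the horocycle flow by running through the arc from $v$ to $Tv$ at constant speed, in time $r(v)$.
\end{proof}

\section{A last example: slow growth of the injectivity radius}

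We prove Theorem \ref{slow}. We may assume that $f$ is nondecreasing for large $t$, by replacing $f(t)$ with $\inf_{t'\ge t}f(t')$. At each stage of the construction above, we insert one more surgery outside $C_n$ before applying Proposition \ref{step}. It adds a distant ring of small handles, which every ray has to pass, and which few lines notice.

Let $0<\theta<1/2$. For every $v\in G$, the arc $v(-\theta,\theta)$ contains both fixed points of some hyperbolic element of $\Gamma_*$. A high power $\gamma$ of this element maps the exterior of a half-plane onto another half-plane, where the two half-planes have disjoint closures contained in $v\{|z|<\theta\}$. The same choice works for all vectors near $v$. Since $T^1S_*$ is compact, we can always arrange that $d(v\cdot o,\gamma v\cdot o)\le L(\theta)$, for a constant $L(\theta)$.

Take the charts $\chi_i$ of $S_n$, and the vectors $v_j$, $0\le j<q_0N$, of the previous section. For each $j$, remove the two half-planes attached to $v_j$, and glue their boundaries by the corresponding element $\gamma_j$. For $N$ larger than some $N_0$, independent of $\theta$, this is a surgery outside $C_n$. The elements $\gamma_j$ belong to the new group.

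A line of $S_n$ whose centre is not removed gives a line of the new surface, and the visits in its initial piece spell the old word. In the charts, the removed centres have Lebesgue measure at most $2\theta q_0$. By Lemma \ref{scheffe}, the word measures change arbitrarily little for $\|\cdot\|_*$ when $\theta\to0$, uniformly in $N\ge N_0$. By Lemma \ref{concat} and (\ref{fd}), we can therefore fix $\theta$ so that, for every $N\ge N_0$, property (i) survives and $Z_n(P_n)$ moves by less than $2^{-n-1}$ for $\bar d$. The rest of the proof of Theorem \ref{main} is unchanged.

We now choose $t_n\ge n$ such that $f(t)\ge n(L(\theta)+2)$ for all $t\ge t_n$. Then we choose $N$ so large that, in each chart $i$, all the half-discs $\{|z-x|<1/N\}$ with $x\in[i,i+1]$ project outside the ball $B(o,t_n+n)$ of $S_n$.

Almost every $v\in T^1\HH$ has $v^-$ in the domain of discontinuity of all the groups $\Gamma_n$. Fix such a vector, and $n$ so large that $v$ is based in $B(o,n)$. After applying an element of $\Gamma_n$, the ray $(g^{-t}v)_{t\ge0}$ ends, in some chart $i$, at a point $x\in[i,i+1]$. It starts outside the half-disc $\{|z-x|<1/N\}$. So it crosses the circle $|z-x|=1/(2N)$ at a time $t\ge t_n$, and at a height at least $\sqrt3/(4N)$.

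The crossing point is within distance $2$ of one of the points $v_j\cdot o$. Since $\gamma_j\in\Gamma$, the injectivity radius of $S$ there is at most
$$
L(\theta)/2+2\le f(t)/n .
$$
This holds for all large $n$, which proves Theorem \ref{slow}.

\end{document}
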